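\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{Remarks}{Remarks}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathcal C}
\newcommand{\bx}{\mathbf x}
\newcommand{\bt}{\mathbf t}
\newcommand{\bp}{\mathbf p}
\newcommand{\eps}{\varepsilon}

\title{The space-time Martin boundary of super-Brownian motion,
and fragmentation of energy and momentum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all nonnegative space-time harmonic functions of super-Brownian
motion in $\R^d$, $d\le4$, and hence all ways of conditioning it on its remote
future. Although the state space is infinite dimensional, the minimal Martin
boundary is finite dimensional. A boundary point consists of a set of
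velocities, no two of which form an acute angle, together with the energy and
momentum of a diffuse cloud. We give the extreme functions explicitly. Each
conditioned process has a backbone whose particles carry an energy $E$ and a
momentum $p$. A particle moves with drift $p$, dies at rate $E-|p|^2/2$, and
divides $(E,p)$ between two children. The main step is to show that every
backbone is recurrent when it is regarded as an electrical network. The
classification is false for $d\ge6$, and we leave $d=5$ open.
\end{abstract}

\section{Introduction}

To condition a Markov process on its remote future is to choose a nonnegative
space-time harmonic function. To know all such conditionings is to know the
space-time Martin boundary. For Brownian motion the answer is short. By a
theorem going back to Widder (1963), every such function is a mixture of the
exponentials $e^{\lambda\cdot x-|\lambda|^2t/2}$, so the only thing that can
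be imposed at time infinity is a velocity. This paper answers the same
question for super-Brownian motion (SBM).

Several conditionings of SBM are classical. Conditioning on survival was
studied by Roelly-Coppoletta and Rouault (1989) and Evans and Perkins (1990),
and Evans (1993) represented the result by an immortal particle. Overbeck
(1993, 1994a, 1994b) placed these examples in the framework of Martin boundary
theory. He studied the additive functions, which give the immortal particle a
drift, and the functions of the total mass, which come from Feller's diffusion.
Dynkin (2002, 2006) proposed the corresponding program for exit measures, that
of describing all extreme $X$-harmonic functions. In that setting Salisbury and
Verzani (1999) found conditionings with finite branching backbones. Salisbury
and Sezer (2013) showed that conditioning on the whole exit measure produces an
infinite backbone governed by fragmentation, and Sezer (2013) showed that in a
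smooth domain almost all of the resulting functions are extreme. These works
construct and analyze particular families. We know of no earlier complete
list of the extreme space-time harmonic functions of SBM, even for $d=1$.

Our goal is to give that list for $d\le4$. It is indexed by triples
$(\Lambda,w,\theta)$, where $\Lambda$ is a finite set of velocities, $w\ge0$
and $\theta\in\R^d$. There are two kinds of boundary points.

If $w=0$, the backbone is a finite tree, with one immortal particle of drift
$\lambda$ for each $\lambda\in\Lambda$. This is possible exactly when
$\lambda\cdot\lambda'<0$ for all distinct $\lambda,\lambda'\in\Lambda$. There
can therefore be up to $d+1$ immortal particles, and no more.

If $w>0$, the backbone is infinite. It consists of at most $2d$ ballistic
lines, with nonzero velocities $\lambda\in\Lambda$, and a cloud with energy $w$
and momentum $w\theta$ which fragments forever. The constraints are now
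\begin{equation}\label{constraints}
\lambda\cdot\lambda'\le0\quad(\lambda\ne\lambda'),\qquad
\Bigl|w\theta+\sum_{\lambda\in A}\lambda\Bigr|^2\le
2w+\sum_{\lambda\in A}|\lambda|^2\quad(A\subset\Lambda).
\end{equation}
All triples satisfying these inequalities strictly occur. Cases of equality
are decided by the finiteness of one explicit integral. The additive functions
correspond to $|\Lambda|=1$, $w=0$, and the remaining functions of the total
mass to $\Lambda=\varnothing$, $\theta=0$. The full statement is
Theorem~\ref{main}.

The central step is Theorem~\ref{recurrent}. Every harmonic function has a
backbone, and we show that for $d\le4$ it is recurrent when time is interpreted
as resistance. The proof moves the branching times along a vector field built
from the voltage. It is in the spirit of the differential Harnack inequality of
Li and Yau (1986), but takes place on a space of trees. Recurrence lets us
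attach a conserved energy and momentum to each particle
(Theorem~\ref{laplace}). This is the only place where the dimension matters.
In Section~\ref{secfrag} we classify the resulting fragmentations, by comparing
their time reversals with the coalescent of Kingman (1982). The idea of
labeling backbone particles by an additive statistic of their descendants is
taken from Salisbury and Verzani (1999) and Salisbury and Sezer (2013). There
the statistic is prescribed in advance. Here we have to find it, and show that
there is no other.

\section{Preliminaries}

\subsection{Super-Brownian motion}

Let $(X_t,P_\mu)$ be SBM in $\R^d$, normalized by
\[
P_\mu e^{-\langle X_t,f\rangle}=e^{-\langle\mu,u_t\rangle},\qquad
\partial_tu=\tfrac12\Delta u-u^2,\quad u_0=f.
\]
Other branching rates are obtained by rescaling mass. As state space we take
the set $\mathcal M_c$ of finite measures with compact support, which the
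process does not leave, and we write $|\mu|=\langle\mu,1\rangle$. See
Le Gall (1999) or Dynkin (2002) for the facts about SBM recalled below.

A Borel function $H:(0,\infty)\times\mathcal M_c\to[0,\infty)$ is
\emph{space-time harmonic}, or simply \emph{harmonic}, if
\[
P_\mu H(t+s,X_s)=H(t,\mu)\qquad\text{for all }s,t>0,\ \mu\in\mathcal M_c .
\]
No regularity or growth condition is imposed. A harmonic $H\ne0$ is
\emph{extreme} if every harmonic function below it is a multiple of it.

\subsection{Poisson representation}

The excursion measures $\N_x$ satisfy $\N_x(X_s\ne0)=1/s$, and for $F\ge0$,
\begin{equation}\label{poisson}
P_\mu F(X_s)=e^{-|\mu|/s}\sum_{n\ge0}\frac1{n!}\int F(\nu_1+\dots+\nu_n)
\prod_{i=1}^n\mu(dx_i)\,\N_{x_i}(X_s\in d\nu_i,\,X_s\ne0).
\end{equation}

\subsection{Moment measures and trees}

A \emph{shape} is a finite plane tree whose root has one child, and whose other
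vertices have two children (\emph{branch vertices}) or none (\emph{leaves}).
For $t<T$ define a $\sigma$-finite measure $\T^T_{t,x}$ as follows. Choose a
shape according to counting measure. Place the root at time $t$ and the leaves
at time $T$. Choose the times of the branch vertices according to Lebesgue
measure, subject to time increasing along edges. Finally run Brownian motion
along the tree, starting from $x$. For $\bx\in(\R^d)^n$ let $\T^T_{t,\bx}$ be
the product of the $\T^T_{t,x_i}$, and let $\mathbf Z$ be the list of the
positions of all leaves. For symmetric $F\ge0$ on $(\R^d)^N$, the moment
formula for SBM reads
\begin{equation}\label{moment}
\frac1{N!}P_\mu\langle X_{T-t}^{\otimes N},F\rangle
=\sum_{n=1}^N\frac1{n!}\int\mu^{\otimes n}(d\bx)\,
\T^T_{t,\bx}\bigl(F(\mathbf Z);\ N\text{ leaves}\bigr).
\end{equation}

\subsection{Trees as electrical networks}

Regard the duration $\ell_e$ of an edge $e$ as a resistance; see Lyons and
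Peres (2016) for the terminology. Let $\C$ be the effective conductance between
the root and the set of leaves. When the root and all leaves are wired
together, let $R_e$ be the resistance of the circuit through $e$. This is
$\ell_e$ plus the effective resistance between the ends of $e$ in the rest of
the network. For the root edge, $R_e=1/\C$.

Given the shape and the times, each coordinate of $\mathbf Z$ is Gaussian with
covariance $\Gamma=\sum_e\ell_e1_e1_e^{\top}$, where $1_e$ is the indicator of
the leaves descending from $e$. Thomson's principle gives
$R_e=\min\{j^\top\Gamma j:1_e^\top j=1\}=(1_e^\top\Gamma^{-1}1_e)^{-1}$.
Hence the density $g_x(\mathbf z)$ of $\mathbf Z$ satisfies
\begin{equation}\label{gauss}
\frac{\partial}{\partial\ell_e}\log g_x(\mathbf z)\ge-\frac d{2R_e},
\qquad
\frac{g_{x+y}(\mathbf z)}{g_x(\mathbf z)}=e^{p\cdot y-\C|y|^2/2},
\end{equation}
where $p\in\R^d$ does not depend on $y$. For the first formula, note that
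$\partial_{\ell_e}\log\det\Gamma=1/R_e$ and that $\Gamma^{-1}$ decreases as
$\ell_e$ grows.

\section{Space-time harmonic functions and their backbones}

\subsection{The backbone}

\begin{lemma}\label{series}
A finite function $H$ is harmonic if and only if
\begin{equation}\label{expansion}
H(t,\mu)=h_0+\sum_{n\ge1}\frac1{n!}\langle\mu^{\otimes n},h_n(t,\cdot)\rangle,
\end{equation}
where $h_0\ge0$ is a constant and the $h_n\ge0$ are Borel, symmetric in $\bx$,
and satisfy
\begin{equation}\label{treeharm}
h_n(t,\bx)=\T^T_{t,\bx}\bigl(h_N(T,\mathbf Z)\bigr),\qquad t<T.
\end{equation}
Here $N$ is the number of leaves. The $h_n$ are finite and are determined by $H$.
\end{lemma}

\begin{proof}
Let $H$ be harmonic and fix $t$. By \eqref{poisson},
\begin{equation}\label{hs}
H(t,\mu)=e^{-|\mu|/s}\sum_{n\ge0}\frac1{n!}\langle\mu^{\otimes n},h^s_n\rangle
\end{equation}
with symmetric $h_n^s\ge0$. For $\mu=\sum_{j\le k}\alpha_j\delta_{x_j}$ the
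series has nonnegative coefficients and converges for all $\alpha_j\ge0$, so it
is entire. Thus \eqref{expansion} holds for finitely supported $\mu$, with
uniquely determined real symmetric $h_n$, and
\[
h^s_n(\bx)=\sum_{J\subset\{1,\dots,n\}}s^{|J|-n}h_{|J|}(t,\bx_J).
\]
Letting $s\to\infty$ shows that $h_n\ge0$. Substituting into \eqref{hs} then
gives \eqref{expansion} for all $\mu$. Also $h_0=H(t,0)$ is constant.
Finally, for a function of the form \eqref{expansion}, formula \eqref{moment}
shows that harmonicity is equivalent to \eqref{treeharm}.
\end{proof}

By \eqref{treeharm}, the measures $h_N(T,\mathbf Z)\T^T_{t,\bx}$ are consistent
in $T$. They define a measure $M_{t,\bx}$, of mass $h_n(t,\bx)$, on forests that
live forever. We call such a forest the \emph{backbone}. The name comes from
the usual Palm interpretation of \eqref{moment}, as in Salisbury and Verzani
(1999). The $H$-transform of SBM started from $\mu$ at time $t$ is the sum of an
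unconditioned SBM and of excursions immigrating at rate $2$ along a forest whose
law is proportional to $\sum_n\frac1{n!}\int\mu^{\otimes n}(d\bx)M_{t,\bx}$.
We will not need this interpretation in the proofs.

\subsection{Recurrence of the backbone}

Fix a shape. Give each vertex $b$ the \emph{height} $y_b$, equal to $T$ minus
its time. The leaves have height $0$, the root $o$ has height $y_o=T-t$, and an
edge $e=(a,b)$ from a parent $a$ to a child $b$ has $\ell_e=y_a-y_b$. For a
branch vertex $b$ write $\partial_b=\partial/\partial y_b$. The next lemma is
deterministic.

\begin{lemma}\label{field}
There are absolute constants $\eps,C>0$ with the following property. For every
shape there are locally Lipschitz functions $F_b$ of the heights, defined when
all $\ell_e>0$ and $y_o>4$, such that $F_o=1$, $F_b=0$ at the leaves, and
$F_a\ge F_b$ for every edge $(a,b)$. Moreover, almost everywhere and for every
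integer $K\ge0$,
\begin{equation}\label{G}
G:=\sum_{b\ \mathrm{branch}}\partial_bF_b-2\sum_{e=(a,b)}\frac{F_a-F_b}{R_e}
\ \ge\ \eps K\Bigl(\C-\frac{2^{K+1}}{y_o-4}\Bigr)-C.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Local quantities.}
At a branch vertex $b$ let $e_0$ be the edge to the parent and $e_1,e_2$ the
edges to the children. Let $\C_i$ be the conductance from $b$ through $e_i$ to
the wired root and leaves. Put
\[
S=\C_0+\C_1+\C_2,\qquad \pi_i=\frac{\C_i}S,\qquad
\tau=\frac{2\pi_1\pi_2}{\pi_1+\pi_2}\le\frac12,\qquad
\rho=\frac{\pi_0}{1-\pi_1}+\frac{\pi_0}{1-\pi_2}.
\]
The series and parallel laws give
\begin{equation}\label{R}
\frac1{R_{e_i}}=S\pi_i(1-\pi_i),\qquad
\frac{\ell_e}{R_e}=1-\pi_i(a)-\pi_0(b)
\quad\text{if }e=(a,b)=e_i(a).
\end{equation}
In the second formula the term $\pi_i(a)$ is absent if $a$ is the root, and
$\pi_0(b)$ is absent if $b$ is a leaf.

Let $U$ be the voltage that equals $1$ at the root and $0$ at the leaves. Let
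$I_e$ be the current in $e$, and write $I_b=I_{e_0}$. Seen from $e_0=(a,b)$, the
part of the network on the side of $a$ is a battery. Its voltage $V$ and
internal resistance $R'\le R_{e_0}$ do not depend on $y_b$, and
\[
I_b=V/R_{e_0},\qquad U_b=V\pi_0,\qquad U_a=V-R'I_b .
\]
We have $\partial_b\C_0=\C_0^2$ and $\partial_b\C_i=-\C_i^2$ for $i=1,2$. Thus
$\partial_bR_{e_0}=-2\pi_1\pi_2/(\pi_1+\pi_2)^2\ge-\frac12$, and
\begin{equation}\label{derivs}
\partial_b\pi_0=\frac{1-\tau}{R_{e_0}},\qquad
\partial_bU_b=(1-\tau)I_b,\qquad \partial_bU_a\ge-\tfrac12I_b .
\end{equation}

Next put $D=1-3\tau-\frac23(\rho-1)$. With $s=\pi_1+\pi_2$ and $P=\pi_1\pi_2$,
\[
D=\frac53-\frac{6P}s-\frac{2(1-s)(2-s)}{3(1-s+P)} .
\]
This is concave in $P\in[0,s^2/4]$. It is at least $\frac13$ at $P=0$, and
equals $(3s-2)^2/(12-6s)$ at $P=s^2/4$. Therefore
\[
D\ge\frac13\Bigl(1-\frac{4P}{s^2}\Bigr)+\frac{4P}{s^2}\,\frac{(3s-2)^2}{12}\ge0 .
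\]
Call $b$ \emph{balanced} if $|\pi_i-\frac13|\le10^{-3}$ for $i=0,1,2$. By the last
bound we can fix $\eps\in(0,1)$ such that $D\ge24\eps$ at every vertex that is
not balanced.

\emph{The field.}
Fix a smooth nondecreasing $\Phi:[0,1]\to[0,1]$ that vanishes on $[0,\frac14]$
and has $\Phi'\ge100$ within $10^{-3}$ of $\frac13$. Let $k_e\ge1$ be the
generation of $e$, and let $\ell^*_e$ be the length of the part of $e$ below
height $4$. Put
\[
\chi_e=\min\{1,(2-k_e^2\ell_e^*)^+\},
\]
and let $\chi_b$ be the product of the $\chi_e$ over the edges from $o$ to $b$.
For a branch vertex $b$ with parent $a$, define
\[
F_b=\chi_b\bigl(U_b+\eps\,\Phi(\pi_0(b))\,(U_a-U_b)\bigr).
\]
Then $F_b\le\chi_aU_a\le F_a$, as required.

To estimate $G$, run a random path down from the root, and write $\mathbf P$ and
$\mathbf E$ for its law and expectation. Having entered an edge $e$, the path
stops there with probability $1-\chi_e$. Otherwise it passes the next vertex and
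enters $e_i$ with probability $\pi_i/(\pi_1+\pi_2)$. Since $\sum2/k^2<4$, every
route to a leaf contains an edge with $\chi_e=0$. So the path passes some branch
vertices $b_1,\dots,b_\nu$ and stops on an edge $e_*$, which satisfies
$\ell^*_{e_*}>(\nu+1)^{-2}$. It enters $e=(a,b)$ with probability
$\chi_aI_e/\C$, and passes $b$ with probability $\chi_bI_b/\C$.

Increasing $y_b$ shortens $e_0$, so $\partial_b\chi_b\ge0$. Since
$U_a-U_b=I_b\ell_{e_0}$, it follows from \eqref{derivs} that
\begin{equation}\label{div}
\sum_b\partial_bF_b\ge\C\,\mathbf E\sum_{j\le\nu}
\bigl(1-\tau-2\eps+\Psi\bigr)(b_j),\qquad
\Psi:=\frac\eps2\,\Phi'(\pi_0)\frac{\ell_{e_0}}{R_{e_0}} .
\end{equation}
For the other sum in $G$ we use, for $e=(a,b)$,
\[
F_a-F_b\le\chi_aI_e\ell_e+(\chi_a-\chi_b)U_b
+\eps\,\chi_aI_a\,\Phi(\pi_0(a))\,\ell_{e_0(a)},
\]
without the last term if $a=o$. Divide by $R_e$ and sum over $e$.

The first term gives $\C$ times the expected sum of $\ell_e/R_e$ over the edges
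entered. By \eqref{R} that sum is at most
$1+\sum_{j\le\nu}(1-\pi_0-\pi_i)(b_j)$, where $i$ is the choice made at $b_j$.
The conditional mean of $1-\pi_0-\pi_i$ is $\tau$. The second term gives at most
$\sum_e(\chi_a-\chi_b)I_e=\C$, because $U_b\le I_eR_e$. For the third term,
\eqref{R} shows that $\ell_{e_0}(1/R_{e_1}+1/R_{e_2})\le1/\pi_0$, which is at
most $4$ when $\Phi(\pi_0)>0$. Altogether,
\begin{equation}\label{trace}
\sum_e\frac{F_a-F_b}{R_e}\le
\C\,\mathbf E\Bigl(2+\sum_{j\le\nu}(\tau+4\eps)(b_j)\Bigr).
\end{equation}
Combining \eqref{div} and \eqref{trace},
\[
G\ge\C\,\mathbf E\Bigl(\sum_{j\le\nu}
\bigl(D+\Psi-10\eps+\tfrac23(\rho-1)\bigr)(b_j)-4\Bigr).
\]

If $b_{j-1}$ and $b_j$ are both balanced, then $\ell_e/R_e\ge\frac14$ for the
edge between them, so $\Psi(b_j)\ge12\eps$. Otherwise
$\frac12(D(b_{j-1})+D(b_j))\ge12\eps$. Hence
$\sum_{j\le\nu}(D+\Psi)(b_j)\ge12\eps(\nu-1)$.
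By \eqref{R}, $\rho$ is the conditional mean of $R_{e_i}/R_{e_0}$. Since
$x-1\ge\log x$ and $R_{e_*}\ge\ell_{e_*}$,
\[
\mathbf E\sum_{j\le\nu}(\rho(b_j)-1)\ge\mathbf E\log(\C R_{e_*})
\ge\log\C-2\,\mathbf E\log(\nu+1).
\]
We conclude that
\[
G\ge\C\,\mathbf E\bigl(2\eps\nu-\tfrac43\log(\nu+1)-16+\tfrac23\log\C\bigr)
\ge\eps\,\C\,\mathbf E\nu-C,
\]
because $\eps\nu-\frac43\log(\nu+1)$ is bounded below, and so is
$\C(\frac23\log\C-C')$ for any constant $C'$.

Finally, the current decreases along each route and the total voltage drop is
$1$. So an edge reaching below height $4$ carries current at most $1/(y_o-4)$.
There are fewer than $2^{K+1}$ edges in the first $K+1$ generations. Thus
$\C\,\mathbf P(\nu\le K)\le2^{K+1}/(y_o-4)$, and \eqref{G} follows.
\end{proof}

For a tree that lives forever, let $\C^T$ be the conductance of its part before
time $T$. It decreases to a limit $\C^\infty$, and the tree is \emph{recurrent}
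if $\C^\infty=0$.

\begin{theorem}\label{recurrent}
Let $d\le4$ and let $H$ be harmonic. For every $t>0$ and $n\ge1$, and almost
every $\bx\in(\R^d)^n$, all trees of the backbone are recurrent
$M_{t,\bx}$-a.e.
\end{theorem}

\begin{proof}
Keeping only the one-leaf shape in \eqref{treeharm}, we see that $h_1$ is
locally integrable in $(t,x)$. Fix $x$ such that $h_1(\cdot,x)$ is locally
integrable. Take $0\le f\in C_c^\infty(0,\infty)$ and
$T>4+\sup\operatorname{supp}f$. For a shape with $N$ leaves and $L>0$, let
\[
W(y)=\int_{|\mathbf z|\le L}g_x(\mathbf z)\,
\min\{h_N(T,\mathbf z),L\}\,d\mathbf z .
\]
This is a smooth function of the heights $y$ of the root and the branch
vertices. Along the vector field $F$ of Lemma~\ref{field}, each $\ell_e$ grows at
rate $F_a-F_b\ge0$. Since $d/2\le2$, \eqref{gauss} gives
\[
\operatorname{div}\bigl(f(T-y_o)\,WF\bigr)\ge
W\bigl(f(T-y_o)\,G-f'(T-y_o)\bigr).
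\]
Integrate over the polyhedron $\{\ell_e>\delta\text{ for all }e\}$. The field
points outward on none of its faces, so the left side has nonpositive integral.
Thus $\int Wf\,(G+C)\le\int W(|f'|+Cf)$ over this polyhedron, and $G+C\ge0$ by
\eqref{G}. Let $\delta\downarrow0$ and $L\uparrow\infty$, and sum over shapes:
\[
\int f(t)\,M_{t,x}(G+C)\,dt\le\int(|f'|+Cf)(t)\,h_1(t,x)\,dt .
\]
The right side is finite and does not depend on $T$. By \eqref{G} and Fatou's
lemma, it bounds $\eps K\int f(t)M_{t,x}(\C^\infty)\,dt$ for every $K$. Hence the
tree is recurrent $M_{t_0,x}$-a.e., for almost every $t_0$.

Given $t$, choose such a $t_0<t$. All subtrees of a recurrent tree are
recurrent. Under $M_{t_0,x}$ the forest after time $t$ is distributed as
$\sum_n\int k_n(\bx)M_{t,\bx}\,d\bx$, where $k_n>0$ is the density of
$\mathbf Z$ under $\T^t_{t_0,x}$. This proves the theorem.
\end{proof}

\subsection{Energy and momentum}

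For $q=(E,p)\in\R\times\R^d$ let
\[
\omega(q)=E-\tfrac12|p|^2,\qquad \mathcal P=\{q:\omega(q)\ge0\}.
\]
Let $\mathsf j$ be the map that replaces the first two entries of a list by
their sum. We use the same symbol for its action on measures. A
\emph{consistent family} is a sequence of symmetric measures $\sigma_n$ on
$\mathcal P^n$, $n\ge1$, such that $\int e^{-tE}d\sigma_1<\infty$ for all $t>0$ and
\begin{equation}\label{consistent}
\mathsf j\sigma_{n+1}=\omega(q_1)\,\sigma_n .
\end{equation}
Two consequences will be used repeatedly. First, for $\sigma_n$-a.e.\ list,
the sum of any sublist lies in $\mathcal P$, and has $\omega>0$ if the sublist has
at least two entries. Second, $\sum_i\omega(q_i)\le\sum_iE_i$, so by induction the
image of $\sigma_n$ under $\sum_iq_i$ is at most $E^{n-1}\sigma_1/(n-1)!$.

A consistent family defines measures $Q_n$ on forests of $n$ plane binary trees,
whose vertices, called \emph{particles}, have labels in $\mathcal P$. A particle
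$u$ with $\omega(q_u)=0$ is terminal. Any other particle has two children, whose
labels add up to $q_u$. Let $\mathsf f$ be a finite plane binary forest with $n$
roots and $N$ leaves. On the event that our forest contains $\mathsf f$, the
labels of the leaves of $\mathsf f$ have distribution
\begin{equation}\label{Q}
\prod_{u\text{ internal in }\mathsf f}\omega(q_u)^{-1}\ \sigma_N .
\end{equation}
These prescriptions are compatible, by \eqref{consistent}. The $Q_n$ are
symmetric. They also satisfy \eqref{consistent}, if $\mathsf j$ is understood to
join the first two trees under a new root.

\begin{theorem}\label{laplace}
Let $d\le4$. The formula
\begin{equation}\label{hsigma}
h_n(t,\bx)=\int\prod_{i=1}^ne^{p_i\cdot x_i-E_it}\,d\sigma_n
\end{equation}
defines a bijection between consistent families and harmonic functions with
$h_0=0$.
\end{theorem}

\begin{proof}
Let $H$ be harmonic. Fix $t$ and $n$, and take $\bx$ as in
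Theorem~\ref{recurrent}. Let $\mathcal G_T$ be generated by the entire genealogy,
including its times, and by the positions from time $T$ on. By \eqref{gauss},
the density of $M_{t,\bx+\mathbf y}$ with respect to $M_{t,\bx}$ on
$\mathcal G_T$ is
\[
\exp\sum_{i=1}^n\bigl(p_i^T\cdot y_i-\tfrac12\C_i^T|y_i|^2\bigr).
\]
This is a reverse martingale, so it converges a.e.\ and in $L^1$ as $T\to\infty$
through the integers. Now $\C_i^T\to0$. Taking $\mathbf y$ to be plus or minus a
basis vector, we see that each $p_i^T$ has a finite limit $p_i$. Hence
$h_n(t,\bx+\mathbf y)=M_{t,\bx}(e^{\bp\cdot\mathbf y})$ for all $\mathbf y$. In
other words,
\[
h_n(t,\bx)=\int e^{\bp\cdot\bx}\,\varpi_n^t(d\bp)\qquad\text{for all }\bx,
\]
for a unique positive measure $\varpi^t_n$.

Insert this in \eqref{treeharm}. Integrating out the Brownian motions produces
the factor
\begin{equation}\label{weight}
\exp\Bigl(\frac12\sum_e\ell_e|p_e|^2\Bigr),
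\end{equation}
where $p_e$ is the total momentum of the leaves descending from $e$. So
$\varpi_n^t$ is obtained from the $\varpi_N^T$ by weighting with \eqref{weight},
summing over shapes, integrating over branching times, and recording the total
momentum of each tree.

Apply the same operation with the $i$th root placed at time $t_i$, and call the
result $\varpi_\bt$, where $\bt=(t_1,\dots,t_n)$. It does not depend on
$T>\max t_i$. Decomposing at the first branch vertex gives, for $t_1<s$,
\[
\varpi_{t_1,t_2,\dots}=e^{(s-t_1)|p_1|^2/2}\varpi_{s,t_2,\dots}
+\int_{t_1}^se^{(r-t_1)|p_1|^2/2}\,\mathsf j\varpi_{r,r,t_2,\dots}\,dr ,
\]
and likewise in the other variables. In particular $\varpi_\bt$ decreases in each
$t_i$. It is therefore dominated by $\varpi_n^{\min t_i}$, and has all exponential
moments. For Borel $\varphi\ge0$ of polynomial growth, the last identity shows
that $\varpi_\bt(\varphi)$ is locally Lipschitz in $\bt$, and then that it is
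$C^1$, with
\begin{equation}\label{ode}
-\partial_{t_1}\varpi_\bt(\varphi)=\varpi_\bt\bigl(\tfrac12|p_1|^2\varphi\bigr)
+\varpi_{t_1,t_1,t_2,\dots,t_n}(\varphi\circ\mathsf j).
\end{equation}
The right side is a sum of functions of the same form. By induction,
$\varpi_\bt(\varphi)$ is completely monotone on $(0,\infty)^n$. By Bernstein's
theorem in several variables [Bochner (1955)], it is the Laplace transform of a
unique positive measure on $[0,\infty)^n$. Uniqueness makes that measure
countably additive in $\varphi$. So there is a symmetric measure $\sigma_n$ with
$\varpi_\bt(\varphi)=\int e^{-\sum E_it_i}\varphi(\bp)\,d\sigma_n$. Equation
\eqref{ode} now becomes \eqref{consistent}, which also shows that $\sigma_n$ is
carried by $\mathcal P^n$. This proves \eqref{hsigma}.

Conversely, take a consistent family and define $h_n$ by \eqref{hsigma}. Write
$E=\sum E_i$. Since all partial sums lie in $\mathcal P$, we have
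$\sum|p_i|\le2d\sqrt{2E}$. If $\mu$ is supported in $\{|x|\le r\}$, the series
\eqref{expansion} is thus at most
\[
\int e^{-tE+2dr\sqrt{2E}}\sum_{n\ge1}\frac{|\mu|^nE^{n-1}}{n!\,(n-1)!}\,
d\sigma_1<\infty .
\]
Under $Q_n$, let the $i$th root be born at time $t_i$, and give each particle an
independent exponential lifetime of rate $\omega(q_u)$. The total death rate
never exceeds $E$, so only finitely many particles are born by time $T$. By
\eqref{Q}, the shape, times and labels of the forest up to time $T$ have
distribution $\prod_ee^{-\ell_e\omega(q_e)}\,d(\text{times})\,\sigma_N$. Since
$\sum_e\ell_eE_e=\sum_i(T-t_i)E_i$, this says that the operation described after
\eqref{weight} takes the measures $e^{-TE}\sigma_N$ to
$e^{-\sum t_iE_i}\sigma_n$. For equal $t_i$ this gives \eqref{treeharm}. For
general $t_i$ it shows that the construction in the first half of the proof
returns the family we started with.
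\end{proof}

\section{Fragmentation system description of the Martin boundary}\label{secfrag}

It remains to classify consistent families. Until Theorem~\ref{main}, the
dimension is arbitrary. Write $q_\lambda=(\frac12|\lambda|^2,\lambda)$. We will
use the elementary facts that $\R^d$ contains at most $2d$ nonzero vectors with
pairwise nonpositive inner products, and at most $d+1$ with pairwise negative
ones.

\subsection{The boundary statistic}

Let $\partial$ be the compact space of ends of a labeled tree, that is, its
terminal particles and infinite rays. We identify a particle with the set of
ends descending from it. The labels then define an additive function
$\mathsf q=(\mathsf E,\mathsf p)$ on the clopen subsets of $\partial$, with
values in $\mathcal P$. Being bounded, it extends to a vector measure, and by
approximation
\begin{equation}\label{borel}
\mathsf q(B)\in\mathcal P\qquad\text{for all Borel }B\subset\partial .
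\end{equation}

\begin{lemma}\label{ends}
For any consistent family and $Q_1$-a.e.\ tree, one of the following holds.
\begin{itemize}
\item[(a)] The tree is finite. Its terminal particles have distinct labels
$q_\lambda$, $\lambda\in\Lambda$, and $\lambda\cdot\lambda'<0$ for
$\lambda\ne\lambda'$.
\item[(b)] The tree is infinite, and
$\mathsf q=\sum_{\lambda\in\Lambda}q_\lambda\delta_{\zeta_\lambda}
+(1,\theta)\,\mathsf m$.
Here $\Lambda$ is a finite set of nonzero vectors, the $\zeta_\lambda$ are distinct
ends, $\theta\in\R^d$, and $\mathsf m$ is a nonatomic measure of mass $w>0$.
\end{itemize}
\end{lemma}

\begin{proof}
For finite trees, (a) follows from
$\omega(q_\lambda+q_{\lambda'})=-\lambda\cdot\lambda'$. For the rest we may
disintegrate with respect to the total label, and assume that
$\sigma_1=\delta_{(E,p)}$ with $E>0$. Then $Q_1$ is a probability.

Explore the tree one split at a time, choosing a current particle with
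probability proportional to $\omega$. At \emph{stage} $k$ there are $k$ current
particles, and they partition $\partial$. Let $\Omega_k\le E$ be the sum of their
values of $\omega$. Every nonterminal particle is eventually split.

Let $\mathsf m$ and $\mathsf p^c$ be the nonatomic parts of $\mathsf E$ and
$\mathsf p$. By \eqref{borel}, $\mathsf p^c\ll\mathsf m$. Put
$\varrho=\mathsf m+\sum_\zeta\omega(\mathsf q\{\zeta\})\delta_\zeta$. Summing over
the particles $B$ at stage $k$,
\begin{equation}\label{rates}
\sum_B\bigl|\omega(\mathsf q(B))-\varrho(B)\bigr|
\le\frac12\sum_B(|\mathsf p|\otimes|\mathsf p|)
\{(\zeta,\zeta')\in B^2:\zeta\ne\zeta'\}\longrightarrow0 .
\end{equation}
So $\Omega_k\to\varrho(\partial)$. If $\varrho=0$, then $\mathsf q$ consists of atoms
$q_\lambda$ whose momenta have pairwise nonpositive inner products. There are
finitely many of these, and once they have been separated all particles are
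terminal. From now on we work on the event that the tree is infinite, where
consequently $\varrho(\partial)>0$.

\emph{Step 1: comparison with a coalescent.}
Condition on the $n$ subtrees at stage $n$, listed in uniformly random order. The
history of the exploration, read backward, is a sequence of mergers of ordered
pairs. By \eqref{Q} and the symmetry of $Q_n$, its conditional law is
$Z^{-1}\prod_{k<n}\Omega_k^{-1}\,\mathbf K$. Here $Z$ is a normalizing constant,
and under $\mathbf K$ each merging pair is chosen uniformly.

Under $\mathbf K$, two given subtrees have merged by stage $k$ with probability
$r_k\le\sum_{j>k}2/(j(j-1))=2/k$. If $p_1,\dots,p_n$ are the momenta at stage $n$,
then
\[
\mathbf K(\Omega_k)=\Omega_n-\frac{r_k}2\Bigl(|p|^2-\sum_i|p_i|^2\Bigr)
\le\Omega_n+\frac{2E}k .
\]
By Jensen's inequality, $Z\ge\prod_{k<n}(\Omega_n+2E/k)^{-1}$. The density with
respect to $\mathbf K$ is therefore at most
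$\prod_{k<n}(\Omega_n+2E/k)/\Omega_k$, which is $e^{o(n)}$ almost surely. The
Borel--Cantelli lemma gives the following principle. \emph{If $\mathbf K(A_n)\le
Ce^{-cn}$ with $c>0$, uniformly in the subtrees at stage $n$, then almost surely only
finitely many of the events $A_n$ occur.}

\emph{Step 2: heavy particles rarely split.}
Fix an integer $L$. For given $n$, call a particle \emph{heavy} if its energy is at
least $L/n$. Let $N_n$ be the number of heavy particles split before stage $n$, and
let $V_n\subset\partial$ be the union of the heavy particles at stage $n$.

A merger that creates a heavy particle involves one of the at most $2En/L$ current
particles with energy at least $L/(2n)$. Under $\mathbf K$, the merger leading to
stage $k$ does this with conditional probability at most $\min\{1,4En/(Lk)\}$. Put
$\eps_L=\int_0^1\min\{1,4E/(Lx)\}\,dx$. By Azuma's inequality and Step 1,
$N_n\le2\eps_Ln$ for all large $n$.

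In the forward direction, the particle split at stage $k$ is heavy with conditional
probability at least $E^{-1}\sum_{B\text{ heavy}}\omega(\mathsf q(B))$. For $k<n$ the
heavy particles at stage $k$ cover $V_n$. Azuma's inequality and \eqref{rates} give
$N_n\ge n\varrho(V_n)/E-o(n)$. Hence
\begin{equation}\label{heavy}
\limsup_{n\to\infty}\varrho(V_n)\le2E\eps_L,
\qquad\text{and }\eps_L\to0\text{ as }L\to\infty .
\end{equation}
Each atom of $\mathsf q$ lies in $V_n$ for large $n$. So every atom has $\omega=0$,
we have $\varrho=\mathsf m$, and $w:=\mathsf m(\partial)>0$. By \eqref{borel} the atoms
have distinct momenta and are finite in number.

\emph{Step 3: momentum is evenly spread.}
Put $\theta=\mathsf p^c(\partial)/w$, and let $g$ be a coordinate of
$\mathsf p^c-\theta\mathsf m$. Then $g\ll\mathsf m$ and $g(\partial)=0$, and we must
show that $g=0$. For the particles $B_1,\dots,B_n$ at stage $n$ put
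\[
g_i=g(B_i)1_{\{|g(B_i)|\le L^2/n\}},\qquad \delta_n=\sum_i|g(B_i)-g_i| .
\]
These are functions of the list of subtrees. At most $|g|(\partial)n/L^2$ values are
truncated, so the union of the corresponding particles has $\mathsf m$-measure at
most $\mathsf m(V_n)+|g|(\partial)/L$. By \eqref{heavy} and absolute continuity,
$\limsup_n\delta_n\to0$ as $L\to\infty$. Also $|\sum_ig_i|\le\delta_n$.

Fix $\eta\in(0,1)$ and let $k=\lfloor\eta^2n/(4L^4)\rfloor$. Under $\mathbf K$, stage
$k$ is an exchangeable partition of $\{1,\dots,n\}$. Order its blocks at random.
Given their sizes, each of the $2^k$ unions of blocks is a uniform subset $J$ of
given cardinality. The inequality of Hoeffding (1963) for sampling without
replacement gives
\[
\mathbf K\Bigl(\Bigl|\sum_{i\in J}g_i\Bigr|>\delta_n+\eta
\text{ for some such }J\Bigr)\le2^{k+1}e^{-\eta^2n/(2L^4)}
\le2e^{-\eta^2n/(4L^4)} .
\]
Any fixed particle $B$ is a union of particles at stage $k$ once $n$ is large. By
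Step 1, $|g(B)|\le2\delta_n+\eta$ for all large $n$. Letting $n\to\infty$, then
$L\to\infty$ and $\eta\to0$, we get $g(B)=0$.
\end{proof}

We call $\xi=(\Lambda,w,\theta)$ the \emph{statistic} of the tree, with $w=0$ and
$\theta=0$ in case (a). Each particle has a \emph{mark} $(A,m)$. Here $A\subset\Lambda$
records the terminal particles (in case (a)) or atoms (in case (b)) descending from it,
and $m$ is its $\mathsf m$-measure, which we call its \emph{mass}. In case (a) all
masses are $0$. Its label is
\[
q(A,m)=\bigl(E(A,m),p(A,m)\bigr)=m(1,\theta)+\sum_{\lambda\in A}q_\lambda .
\]
Write $\omega_A(m)=\omega(q(A,m))$. In case (b), since $\mathsf m$ is nonatomic and the
root is not terminal, \eqref{borel} gives
\begin{equation}\label{necessary}
\omega_A(m)\ge0\quad(A\subset\Lambda,\ 0\le m\le w),\qquad\omega_\Lambda(w)>0 .
\end{equation}
Each $\omega_A$ is strictly concave, or linear with slope $1$. So the first condition
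is equivalent to \eqref{constraints}, and implies that $\omega_A>0$ on $(0,w)$. For
$|A|\le1$ we have
\[
\omega_A(m)=m(\beta_A-\alpha m),\qquad \alpha=\tfrac12|\theta|^2,\quad
\beta_\varnothing=1,\quad\beta_{\{\lambda\}}=1-\theta\cdot\lambda>0 .
\]

\subsection{The functions $H_\xi$}

Let $e_{A,m}(t,x)=\exp(p(A,m)\cdot x-E(A,m)t)$.

Suppose first that $w=0$ and $\theta=0$. Call $\xi$ \emph{admissible} if
$\lambda\cdot\lambda'<0$ for distinct $\lambda,\lambda'\in\Lambda$. For
$\Lambda=\varnothing$ put $H_\xi=1$. Otherwise define $c_{\{\lambda\}}=1$ and
$c_A=\omega_A(0)^{-1}\sum_{\varnothing\ne B\subsetneq A}c_Bc_{A\setminus B}$ for
$|A|\ge2$, and put
\begin{equation}\label{Hfinite}
H_\xi(t,\mu)=\frac1{c_\Lambda}\sum_{\{A_1,\dots,A_n\}}\
\prod_{i=1}^nc_{A_i}\langle\mu,e_{A_i,0}(t,\cdot)\rangle ,
\end{equation}
where the sum is over the partitions of $\Lambda$.

Now let $w>0$ and $0\notin\Lambda$, and assume \eqref{necessary}. The coefficients
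become functions of the mass, solving the convolution equations
\begin{equation}\label{volterra}
\omega_A(m)\,c_A(m)=\sum_{B\subset A}\int_0^mc_B(m')\,c_{A\setminus B}(m-m')\,dm' .
\end{equation}

\begin{lemma}\label{coeff}
For $|A|\le1$, equation \eqref{volterra} has positive continuous solutions on $(0,w)$
with $c_\varnothing(0+)=1$ and $c_{\{\lambda\}}(m)\sim m^{2/\beta_{\{\lambda\}}-1}$ as
$m\downarrow0$. They grow at most like a power of $1/(w-m)$ as $m\uparrow w$. They are
bounded near $w$ if $\omega_A(w)>0$ for all $|A|\le1$.
\end{lemma}

\begin{proof}
Write $c_\varnothing=1+f$. The equation becomes $mf-2\int_0^mf=\alpha m^2+R$, where
$R=\alpha m^2f+f*f$. It holds if
\[
f(m)=\alpha m(1+2\log m)+\frac{R(m)}m+2m\int_0^m\frac{R(x)}{x^3}\,dx .
\]
On a short interval $(0,m_0]$, the right side is a contraction of the unit ball of
continuous functions for the norm $\sup|f(m)|m^{-3/4}$. We take its fixed point.

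For $c=c_{\{\lambda\}}$, $\beta=\beta_{\{\lambda\}}$ and $\kappa=2/\beta$, the equation is
$mc-\kappa\int_0^mc=\tilde R$, where $\tilde R=(\alpha m^2c+2f*c)/\beta$. It holds if
\[
c(m)=m^{\kappa-1}+\frac{\tilde R(m)}m
+\kappa m^{\kappa-1}\int_0^m\frac{\tilde R(x)}{x^{\kappa+1}}\,dx .
\]
On a short interval this is a contraction for the norm $\sup|c(m)|m^{1-\kappa}$, and
again we take the fixed point.

Once a solution is known on $(0,m_0]$, equation \eqref{volterra} on $[m_0,2m_0]$ is a
linear Volterra equation with positive data. So the solutions extend uniquely, and stay
positive, as long as $\omega_\varnothing$ and $\omega_A$ are positive. On $[w/2,w)$ we
have $\omega_A(m)\ge\text{const}\cdot(w-m)$ by concavity, and
\[
c_\varnothing*c_\varnothing(m)\le C\int_0^mc_\varnothing,\qquad
c_\varnothing*c(m)\le C\int_0^mc+C\sup_{(0,m]}c_\varnothing .
\]
Gronwall's inequality gives the polynomial bounds.
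\end{proof}

We fix these solutions. For $|A|\ge2$ define $c_A$ inductively as the minimal
$[0,\infty]$-valued solution of \eqref{volterra}, obtained by iteration from $0$. Define
$c_\Lambda(w)$ by \eqref{volterra} as well, and call $\xi$ \emph{admissible} if
$c_\Lambda(w)<\infty$.

If the inequalities \eqref{constraints} are strict, then $\xi$ is admissible. Indeed,
$\omega_A$ is then bounded below on $[0,w]$ for $|A|\ge2$, so $c_A$ solves a linear
Volterra equation with bounded kernel. By induction each $c_A$ is integrable on $(0,w]$,
and is bounded outside every neighborhood of $0$.

A \emph{configuration} is a list of marks $(A_i,m_i)_{i\le n}$ in which the $A_i$ are
disjoint, possibly empty, with union $\Lambda$, and $\sum m_i=w$. On configurations define
the measure
\[
\gamma_n^*=\prod_{i=1}^nc_{A_i}(m_i)\,dm_1\cdots dm_{n-1}.
\]
By \eqref{volterra},
\begin{equation}\label{marked}
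\mathsf j\gamma_{n+1}=\omega_{A_1}(m_1)\,\gamma_n
\end{equation}
holds for $\gamma=\gamma^*$, where $\mathsf j$ takes the union of the sets and adds the
masses. For admissible $\xi$ put
\begin{equation}\label{Hinfinite}
H_\xi(t,\mu)=\frac1{c_\Lambda(w)}\sum_{n\ge1}\frac1{n!}
\int\prod_{i=1}^n\langle\mu,e_{A_i,m_i}(t,\cdot)\rangle\,d\gamma_n^* .
\end{equation}
The images of the $\gamma_n^*/c_\Lambda(w)$ under the label map form a consistent family.
So $H_\xi$ is harmonic, by the second half of the proof of Theorem~\ref{laplace}.

By \eqref{Q}, the associated tree is a branching process. A particle marked $(A,m)$ has
children marked $(B,m')$ and $(A\setminus B,m-m')$ with probability
\begin{equation}\label{split}
\frac{c_B(m')\,c_{A\setminus B}(m-m')}{\omega_A(m)\,c_A(m)}\,dm' .
\end{equation}
Its statistic is $\xi$ almost surely. Indeed, minimality of the $c_A$ says precisely that
the elements of $\Lambda$ are separated after finitely many splits. It remains to check
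that the mass tends to $0$ along every ray. For $|A|\le1$ and $0<m<w$, the tree started
from $(A,m)$ comes from a consistent family, whether or not $\xi$ is admissible. A ray in it
with limiting mark $(B,m')$, $m'>0$, would be an atom of $\mathsf q$ with
$\omega=\omega_B(m')>0$, and Lemma~\ref{ends} excludes this.

In the same way \eqref{Hfinite} is harmonic, and for $\Lambda\ne\varnothing$ its tree has
statistic $(\Lambda,0,0)$.

\subsection{Uniqueness, and the main theorem}

\begin{lemma}\label{unique}
Suppose that a consistent family has $\sigma_1(\mathcal P)=1$, and that its statistic is
almost surely equal to a constant $\xi$. Then $\xi$ is admissible, and the family is that
of $H_\xi$.
\end{lemma}

\begin{proof}
Let $\gamma_n$ be the distribution of the marks of the roots under $Q_n$. These measures are
finite and symmetric, they satisfy \eqref{marked}, and \eqref{Q} holds with marks in place
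of labels. If $w=0$, then $\gamma_{|\Lambda|}$ is uniform on the orderings of $\Lambda$, and
\eqref{marked} determines the others. So assume that $w>0$.

Call a configuration \emph{separated} if all $|A_i|\le1$. There is an $n_0>|\Lambda|$ such
that $\gamma^*_n$ is finite on separated configurations for $n\ge n_0$. Indeed, the only
issue is the region where one mass equals $w-x$ with $x$ small. There the convolution of the
remaining factors is $O(x^{n-|\Lambda|-2})$, which for large $n$ beats the polynomial bound
of Lemma~\ref{coeff}. We will show that $\gamma$ and $\gamma^*$ are proportional on these
configurations, by comparing their moments.

A \emph{state} is a list $\mathsf s=(A_i,k_i)_{i\le n}$, $n\ge n_0$, where the $A_i$ are as in
a separated configuration and the $k_i\ge0$ are integers. Think of $k_i$ as a number of tokens
held by particle $i$. For $\bar\gamma=\gamma+\gamma^*$ define
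\[
\bar Y(\mathsf s)=\int_{\{\text{the sets are }A_1,\dots,A_n\}}
\prod_im_i^{k_i}\,d\bar\gamma_n\in(0,\infty),
\]
and define $Y$ in the same way from $\gamma$. Let $\mathsf s^i$ be $\mathsf s$ with a token
added at $i$. If $\mathsf s$ has no tokens, then
\begin{equation}\label{rel1}
Y(\mathsf s)=\frac1w\sum_iY(\mathsf s^i).
\end{equation}
Otherwise let $i$ be the first index with a token, and write $(A,k)=(A_i,k_i)$. Since
$\beta_Am=\alpha m^2+\omega_A(m)$, relation \eqref{marked} gives
\begin{equation}\label{rel2}
Y(\mathsf s)=\frac\alpha{\beta_A}Y(\mathsf s^i)+\frac1{\beta_A}
\sum_{B\subset A}\sum_{j=0}^{k-1}\binom{k-1}jY(\mathsf s^{B,j}),
\end{equation}
where $\mathsf s^{B,j}$ has $(B,j),(A\setminus B,k-1-j)$ in place of $(A,k)$. The same relations
hold for $\bar Y$. Dividing those for $\bar Y$ by $\bar Y(\mathsf s)$ gives the transition
probabilities of a Markov chain on states, for which $Y/\bar Y$ is a bounded harmonic function.

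We can realize this chain as follows. Sample the masses from the law proportional to
$\prod m_i^{k_i}\bar\gamma_n$ with the given sets. Given the masses, sample the marked forest
descending from them according to $\bar\gamma$. Then repeat these moves.
\begin{itemize}
\item If there are no tokens, give one to particle $i$ with probability $m_i/w$.
\item Otherwise take the first particle $i$ that has a token. With probability
$\alpha m_i/\beta_{A_i}$, give it another. Failing that, remove one of its tokens, replace it by its
children, and pass each of its remaining tokens independently to a child chosen in proportion to mass.
\end{itemize}
The computations leading to \eqref{rel1} and \eqref{rel2} show by induction that, given the states
so far, the current masses have law proportional to $\prod m_i^{k_i}\bar\gamma_n$. So the states do
follow our chain.

For both $\gamma$ and $\gamma^*$, the mass measure on the ends is nonatomic. Thus only finitely many
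particles have mass above any given positive level. Also, terminal particles have mass $0$, so they
never receive tokens. Once selected, a particle receives a geometric number of extra tokens and then
splits, and the parameters $\alpha m_i/\beta_{A_i}<1$ tend to $0$ along the successive splits. By the law
of large numbers, only $o(N)$ extra tokens are created during the first $N$ splits. But each split uses
up a token. So the first type of move occurs $N-o(N)$ times. In other words, the set of $n$ for which
the chain visits a tokenless state with $n$ particles has density one, almost surely.

By symmetry, $Y/\bar Y$ takes the same value at all tokenless states with $n$ particles. Run two
independent copies of the chain from any two states. The bounded martingales $Y/\bar Y$ along them have
the same limit, because two sets of density one meet infinitely often. Taking expectations shows that
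$Y/\bar Y$ is constant. Since the masses are bounded, it follows that $\gamma_n=c\gamma_n^*$ on separated
configurations for all $n\ge n_0$, with a single constant $c<\infty$.

Finally, start from any configuration and split particles by a fixed rule. Split the first one with
$|A|\ge2$ if there is one, and otherwise the first nonterminal one. Stop on reaching a separated
configuration with at least $n_0$ particles. Under $\gamma$ this takes finitely many steps. So \eqref{Q}
expresses each $\gamma_n$ as a sum of nonnegative integrals against the measures just identified. The same
expression holds for $\gamma_n^*$, by \eqref{marked} and the minimality of the $c_A$. Since $\gamma_1$ has
mass $1$, we get $c>0$, then $\gamma_n=c\gamma_n^*$ for all $n$, and $c_\Lambda(w)=1/c<\infty$.
\end{proof}

Let $\mathcal B$ be the set of admissible triples, and write
$E(\xi)=w+\frac12\sum_{\lambda\in\Lambda}|\lambda|^2$. The families appearing in Lemma~\ref{unique} form a
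Borel set, on which the statistic is Borel and injective. By the Lusin--Souslin theorem, $\mathcal B$ and
the map $\xi\mapsto H_\xi$ are Borel. Our main result is the following.

\begin{theorem}\label{main}
Let $1\le d\le4$. The extreme space-time harmonic functions of super-Brownian motion in $\R^d$ are exactly
the positive multiples of the functions $H_\xi$, $\xi\in\mathcal B$, defined in \eqref{Hfinite} and
\eqref{Hinfinite}. Every nonnegative space-time harmonic function has a unique representation
\[
H(t,\mu)=\int_{\mathcal B}H_\xi(t,\mu)\,\Theta(d\xi).
\]
The measures $\Theta$ that occur are those with $\int e^{-tE(\xi)}\Theta(d\xi)<\infty$ for all $t>0$.
\end{theorem}

\begin{proof}
The mass of $\Theta$ at $(\varnothing,0,0)$ must be $h_0$, and $H-h_0\ge0$ by Lemma~\ref{series}. So assume
that $h_0=0$. Let $(\sigma_n)$ be the family given by Theorem~\ref{laplace}, and let $\Theta$ be the
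distribution of the statistic under $Q_1$.

The statistic of a forest can be computed after joining its trees, and does not depend on how they are
ordered or joined. So we can disintegrate $Q_n=\int Q_n^\xi\,\Theta(d\xi)$, where for $\Theta$-a.e.\ $\xi$
the measures $Q_n^\xi$ are symmetric and satisfy \eqref{consistent}, and $Q_1^\xi$ is a probability carried
by trees with statistic $\xi$. They are thus the forest measures of a family as in Lemma~\ref{unique}. That
lemma gives $\xi\in\mathcal B$ and the representation. The integrability condition is the one satisfied by
$\sigma_1$.

Conversely, mixing the families of the $H_\xi$ by any $\Theta$ with this integrability gives a consistent
family, and hence a harmonic function. Its statistic has distribution $\Theta$. Since the harmonic function
determines the family, $\Theta$ is unique. Uniqueness shows that the extreme functions are those for which
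$\Theta$ is a point mass.
\end{proof}

\begin{Remarks}
(i) The backbone of $H_\xi$ can be read off from the proof of Theorem~\ref{laplace}. A particle marked
$(A,m)$ moves as a Brownian motion with drift $m\theta+\sum_{\lambda\in A}\lambda$. It dies at rate
$\omega_A(m)$, and its mark is passed to two children by \eqref{split}, or by the discrete analogue of
\eqref{split} if $w=0$.

(ii) Write $\hat\mu(\lambda)=\int e^{\lambda\cdot x}\mu(dx)$. If $\lambda\cdot\lambda'<0$, the extreme
function with two immortal particles is
\[
e^{-(|\lambda|^2+|\lambda'|^2)t/2}\bigl(\hat\mu(\lambda+\lambda')
+\tfrac12|\lambda\cdot\lambda'|\,\hat\mu(\lambda)\hat\mu(\lambda')\bigr).
\]
For $\xi=(\varnothing,w,0)$ we have $c_\varnothing=1$, and we recover the function
$e^{-wt}\sqrt{|\mu|/w}\,I_1(2\sqrt{w|\mu|})$ associated with Feller's diffusion.

(iii) If $\theta=0$ and $w>0$, then $\omega_A(m)\ge m$, so the functions $m^{|A|}$ form a supersolution of
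\eqref{volterra}, and they equal $c_A$ for $|A|\le1$. Hence every set of nonzero vectors with pairwise
nonpositive inner products is admissible. In particular, the bound of $2d$ ballistic lines is attained.

(iv) Let $\mu_y$ be the translate of $\mu$ by $y$. Each $H_\xi$ satisfies
$H_\xi(t+s,\mu_y)=e^{p\cdot y-Es}H_\xi(t,\mu)$ with $(E,p)\in\mathcal P$. So for $d\le4$ every harmonic
function is completely monotone in $t$, and obeys the sharp Harnack inequality
\[
H(t+s,\mu_y)\le e^{|y|^2/(2s)}H(t,\mu),
\]
whose constant does not depend on $\mu$.

(v) Some restriction on the dimension is necessary. For $d\ge6$ the function
$v(x)=12(1+x_1^2+\dots+x_6^2)^{-2}$ solves $\frac12\Delta v+v^2=0$. The products $h_n=\prod_iv(x_i)$ satisfy
\eqref{treeharm}, because the branching diffusion with drift $\nabla\log v$ and bounded branching rate $v$
does not explode. So $e^{\langle\mu,v\rangle}$ is harmonic. It is not a mixture of the $H_\xi$, since $v$ is
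not convex. For $d=5$ we do not know whether Theorem~\ref{recurrent} holds. In every dimension, our proof
gives the representation of Theorem~\ref{main} for those $H$ whose backbone is recurrent.
\end{Remarks}

\end{document}
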